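\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hn}{\mathcal{H}^n}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\var}{\mathbf{v}}
\newcommand{\mass}{\mathbf{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\title[Decomposition of varifolds]{Varifolds of bounded first variation are superpositions of rectifiable sets}
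\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allard's theorem says that an $n$-varifold $V$ in $\R^d$ with locally bounded first variation is rectifiable where its density is positive. We show that, with no assumption on the density,
\[
V=\int \var(E_\omega)\,d\lambda(\omega),
\]
where each $E_\omega$ is a Borel subset of an $n$-dimensional $C^1$ submanifold and $\var(E_\omega)$ is the associated multiplicity one varifold. In particular, $V$ gives no mass to any purely $n$-unrectifiable set, whatever its dimension. One cannot replace $C^1$ by $C^2$. The corresponding statement for normal currents, a weak form of a problem of Morgan, is false by an example of Schioppa; we deduce that it is true for mass minimising currents. We also treat positive pluriharmonic currents and occupation measures of continuous semimartingales.
\end{abstract}

\maketitle
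\tableofcontents

\section{Introduction}

Weak limits of $n$-dimensional surfaces with real weights need not be $n$-dimensional. A family of parallel planes, each carrying a small weight, may converge to a measure which lives on the product of $\R^n$ with a Cantor set, or to Lebesgue measure. In these examples the limit is still an average of surfaces. This paper is about whether that is always so, provided that the surfaces have bounded total mean curvature.

The model comes from functions. If $f$ has bounded variation, then $Df$ may be very diffuse, and yet the coarea formula writes it as an integral of rectifiable hypersurfaces, with no cancellation. Morgan \cite[Problem 3.8]{arcata} asked whether every normal $n$-current in $\R^d$ is, in the same way, an integral of integral currents. Zworski \cite{zworski} pointed out that non-involutive plane fields are an obstruction. One may then weaken the question, and ask only that the pieces be rectifiable and that their masses add up. In this form the answer is positive for $n=1$, by a theorem of Smirnov \cite{smirnov}, and for $n=d-1$, by work of Alberti \cite{rankone}; see the survey \cite{am}. It is negative in the intermediate dimensions: Schioppa \cite{schioppa} constructed a simple normal $n$-current in $\R^{n+2}$ whose support is purely $2$-unrectifiable.

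We consider the same decomposition problem for varifolds. An $n$-varifold in an open set $U\subset\R^d$ is a Radon measure $V$ on $U\times G(d,n)$, and its weight $\|V\|$ is its projection to $U$. It has \emph{locally bounded first variation} if the functional
\[
\delta V(Z):=\int P_S:DZ(x)\,dV(x,S),\qquad Z\in C_c^\infty(U;\R^d),
\]
is given by a Radon measure; here $P_S$ is the orthogonal projection onto $S$. The basic structural result is due to Allard.

\begin{theorem}[{\cite[5.5]{allard}}]\label{t:allard}
Let $V$ be an $n$-varifold with locally bounded first variation. If
\begin{equation}\label{e:density}
\limsup_{r\to0}\frac{\|V\|(B(x,r))}{r^n}>0\quad\text{for $\|V\|$-almost every }x,
\end{equation}
then $V$ is rectifiable.
\end{theorem}

This has been extended to generalised varifolds by Ambrosio and Soner \cite{as}, to anisotropic energies by De Philippis, De Rosa and Ghiraldin \cite{ddg}, and to general differential constraints by Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{adhr}, following \cite{dr}. See \cite{dgpr} for recent quantitative estimates. The rectifiability statements in these works concern sets of $\sigma$-finite $\hn$ measure. Much less is known where the density vanishes. There, \cite{adhr} shows that $\|V\|$ is absolutely continuous with respect to the $n$-dimensional integralgeometric measure, and Smirnov's theorem decomposes $\|V\|$ into curves. Neither fact produces a surface, since Schioppa's current has both properties. As far as we are aware, it was not known whether a stationary $2$-varifold in $\R^4$ can be supported on a purely $2$-unrectifiable set.

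Let us call \emph{$n$-patch} a Borel subset $E$ of an embedded $n$-dimensional $C^1$ submanifold $M$, with $\hn(E)<\infty$. It defines a rectifiable varifold of multiplicity one,
\[
\var(E)(\varphi):=\int_E\varphi(x,T_xM)\,d\hn(x).
\]
We say that $V$ is a \emph{superposition of patches} if there are a $\sigma$-finite measure space $(\Omega,\lambda)$ and $n$-patches $E_\omega$, $\omega\in\Omega$, such that for every Borel function $\varphi\geq0$ the map $\omega\mapsto\var(E_\omega)(\varphi)$ is measurable and
\begin{equation}\label{e:super}
\int\varphi\,dV=\int_\Omega\var(E_\omega)(\varphi)\,d\lambda(\omega).
\end{equation}
Our main result solves the decomposition problem in all dimensions and codimensions.

\begin{theorem}\label{t:main}
Let $1\leq n\leq d$. Every $n$-varifold $V$ with locally bounded first variation in an open subset of $\R^d$ is a superposition of patches. In particular, $\|V\|(\Sigma)=0$ for every purely $n$-unrectifiable Borel set $\Sigma$.
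\end{theorem}

\begin{remark}
Theorem \ref{t:main} contains Theorem \ref{t:allard}. Indeed, under \eqref{e:density} the weight is carried by a set of $\sigma$-finite $\hn$ measure. A patch meets the purely unrectifiable part of this set in a null set, and has the same tangent planes as the rectifiable part almost everywhere on their intersection.
\end{remark}

Theorem \ref{t:main} will follow from a statement about matrix-valued measures. Let $T$ be a Radon measure on $U$ with values in the symmetric positive semidefinite $d\times d$ matrices. We always write
\[
T=a\rho,\qquad \rho:=\tr T,
\]
where $a$ is a Borel field of positive semidefinite matrices of trace one. We call $T$ \emph{admissible} if there are Radon measures $b$ and $c$ on $U$, with values in $\R^d$ and $\R$, such that
\begin{equation}\label{e:adm}
\int D^2\varphi:dT=\int\nabla\varphi\cdot db+\int\varphi\,dc\qquad\text{for all }\varphi\in C_c^\infty(U).
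\end{equation}
This holds, for example, when the divergence of $T$ is a measure.

\begin{theorem}\label{t:tensor}
Let $T=a\rho$ be admissible in $U$. Let $V$ be an $n$-varifold in $U$ such that $\|V\|\ll\rho$ and $S\subset\im a(x)$ for $V$-almost every $(x,S)$. Then $V$ is a superposition of patches. In particular,
\begin{equation}\label{e:pure}
\rho\big(\{x\in\Sigma:\ \rank a(x)\geq n\}\big)=0
\end{equation}
for every purely $n$-unrectifiable Borel set $\Sigma\subset U$.
\end{theorem}

We give three applications. The first says that the weak form of Morgan's problem has a positive answer for solutions of the Plateau problem with real coefficients. Here $\mass$ denotes mass, as in \cite[4.1.7]{federer}.

\begin{corollary}\label{c:currents}
Let $N$ be a compactly supported normal $n$-current in $\R^d$ which minimises mass among compactly supported normal currents with the same boundary. Then there are a $\sigma$-finite measure $\lambda$ and rectifiable $n$-currents $R_\omega$ of multiplicity one such that
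\[
N=\int R_\omega\,d\lambda(\omega)\qquad\text{and}\qquad\mass(N)=\int\mass(R_\omega)\,d\lambda(\omega).
\]
\end{corollary}

\begin{corollary}\label{c:complex}
Let $\Theta$ be a strongly positive current of bidimension $(k,k)$, $k\geq1$, in an open subset of $\C^m$, with $dd^c\Theta=0$. Then $\Theta$ is an integral of currents of integration over $2k$-patches whose tangent planes are almost everywhere complex and carry the complex orientation.
\end{corollary}

Holomorphic discs cannot be used in place of patches here, because there are positive closed currents whose support contains no such disc; see \cite{dujardin}.

\begin{corollary}\label{c:semimart}
Let $X$ be a continuous semimartingale in $\R^d$. Write its matrix of quadratic covariations as $d\langle X\rangle_t=\alpha_t\,d\kappa_t$, where $\kappa=\tr\langle X\rangle$. If $\Sigma$ is a purely $n$-unrectifiable Borel set, then almost surely
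\[
\int_0^\infty\mathbf 1_{\{X_t\in\Sigma,\ \rank\alpha_t\geq n\}}\,d\kappa_t=0.
\]
\end{corollary}

For $n=d$ the set $\Sigma$ is just a Lebesgue null set, and this is the qualitative form of Krylov's estimate \cite[Chapter 2]{krylov}. The next two remarks show that the theorems are sharp in two respects.

\begin{remark}[The patches need not be $C^2$]
In $\R^3$, let $S(x)=\ker(dx_3-x_1\,dx_2)$ and $V=\leb^3\otimes\delta_{S(x)}$. Since $S$ is smooth, $V$ has locally bounded first variation. Suppose that a $C^2$ surface is tangent to $S$ on a set of positive area. Then part of it is a graph $x_3=g(x_1,x_2)$ with $\nabla g=(0,x_1)$ on a set of positive measure. At a density point of this set, $\partial_2\partial_1g=0$ and $\partial_1\partial_2g=1$, which is absurd. So the patches cannot lie on $C^2$ surfaces. Menne \cite{menne} proved that integral varifolds with locally bounded first variation are carried by countably many $C^2$ submanifolds. Hence $V$ is not an integral of such varifolds either.
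\end{remark}

\begin{remark}[Positivity is needed]
Let $\tau\mu$ be Schioppa's $2$-current in $\R^4$, and view $\tau(x)$ as an antisymmetric matrix of rank two. On $\R^4\times\R^4$, the symmetric matrix-valued measure
\[
\begin{pmatrix}0&\tau(x)\\ \tau(x)^{\mathsf T}&0\end{pmatrix}(\mu\times\leb^4)
\]
has a measure as its divergence, and its range contains the plane $\im\tau(x)\times\{0\}$. The varifold with these planes and weight $\mu\times\leb^4$ is not a superposition of patches. If it were, some patch would project onto a $2$-rectifiable set meeting $\spt\mu$ in positive $\mathcal H^2$ measure.
\end{remark}

\subsection{Outline of the proof}
We write the weight as the image of Lebesgue measure on a cube under the gradient of a convex function $u$. The main step is the inclusion
\begin{equation}\label{e:key}
\im a(\nabla u(p))\subset\im D^2u(p)\qquad\text{for almost every }p.
\end{equation}
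If $D^2u(p)v=0$, then the Legendre transform $\psi$ of $u$ grows faster than any quadratic in the direction $v$ at the point $x=\nabla u(p)$. In Section \ref{s:growth} we show that this forces $a(x)v=0$. To do so, we spread each point $x$ into a probability measure with center of mass $x$ and covariance close to $2ta(x)$, in such a way that the mean of $\psi$ changes by $O(t)$. In Section \ref{s:decomp} we use \eqref{e:key} to pull the planes of $V$ back to the cube. There, a theorem of Alberti gives $C^1$ surfaces tangent to them on large sets, and the images of these sets under $\nabla u$ are the patches. Section \ref{s:final} contains the proofs of Theorem \ref{t:main} and of the corollaries.

Some of these ideas have been used before for other purposes. Krylov's estimate is proved by composing a diffusion with a convex solution of a Monge--Amp\`ere equation \cite{krylov}. Serre \cite{serre} tested divergence-free positive tensors against Brenier maps. Transport between a surface and a solid ball is used by Brendle and Eichmair \cite{be}, and for rectifiable varifolds by Santilli \cite{santilli}, to prove isoperimetric inequalities. The decomposition of Lebesgue measure along an arbitrary plane field follows Alberti \cite{lusin,rankone}.

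\section{Preliminaries}

\subsection{Notation}
We write $\leb^N$ for Lebesgue measure in $\R^N$, $\hn$ for Hausdorff measure, and $F_\#\mu$ for the image of $\mu$ under $F$. For matrices, $A:B=\tr(A^{\mathsf T}B)$. The Grassmannian of $n$-dimensional subspaces of $\R^d$ is $G(d,n)$. A set is purely $n$-unrectifiable if it meets every $n$-dimensional $C^1$ submanifold in an $\hn$-null set. The subdifferential of a convex function $\psi$ at $x$ is $\partial\psi(x)$.

\subsection{Varifolds}
Every varifold disintegrates as $V=\|V\|\otimes V_x$, where $x\mapsto V_x$ is a Borel family of probability measures on $G(d,n)$. By \cite[Lemma 3.22]{kallenberg}, there is a Borel map $\sigma:\R^d\times(0,1)\to G(d,n)$ with
\begin{equation}\label{e:random}
\sigma(x,\cdot)_\#\big(\leb^1|_{(0,1)}\big)=V_x.
\end{equation}
The class of superpositions of patches is closed under positive multiples and countable sums: one rescales $\lambda$, or takes the disjoint union of the parameter spaces.

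\subsection{Convex functions}
Let $Q=(0,1)^d$.

\begin{theorem}[Brenier \cite{brenier}]\label{t:brenier}
For every compactly supported probability measure $\mu$ on $\R^d$ there is a convex function $u:Q\to\R$ with $(\nabla u)_\#(\leb^d|_Q)=\mu$.
\end{theorem}

\begin{theorem}[Alexandrov; see {\cite[Theorem 14.25]{villani}}]\label{t:alex}
Let $u:Q\to\R$ be convex. For almost every $p\in Q$, the function $u$ is differentiable at $p$ and there is a symmetric matrix $D^2u(p)$ such that, as $q\to0$,
\begin{align*}
u(p+q)&=u(p)+\nabla u(p)\cdot q+\tfrac12\,q\cdot D^2u(p)q+o(|q|^2),\\
\nabla u(p+q)&=\nabla u(p)+D^2u(p)q+o(|q|).
\end{align*}
In the second line, $p+q$ ranges over the points where $u$ is differentiable.
\end{theorem}

In particular, $\nabla u$ has approximate differential $D^2u$ almost everywhere.

\subsection{Two Lusin-type theorems}

\begin{theorem}[{\cite[3.1.8 and 3.1.16]{federer}}]\label{t:whitney}
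Let $W\subset\R^N$ be an open cube, and let $F:W\to\R^d$ be a Borel map with an approximate differential $DF$ almost everywhere. For every $\varepsilon>0$ there is a $C^1$ map $\widetilde F:\R^N\to\R^d$ such that $F=\widetilde F$ and $DF=D\widetilde F$ outside a subset of $W$ of measure less than $\varepsilon$.
\end{theorem}

\begin{theorem}[Alberti {\cite[Theorem 1]{lusin}}]\label{t:alberti}
Let $W\subset\R^N$ be an open cube, and let $B:W\to\R^{k\times N}$ be Borel. For every $\varepsilon>0$ there is a $C^1$ map $G:W\to\R^k$ such that $DG=B$ outside a set of measure less than $\varepsilon$.
\end{theorem}

In \cite{lusin} this is stated for $k=1$; one applies it to each row of $B$.

\subsection{Stationary diffusions}
We need the superposition principle of Figalli and Trevisan, only for solutions that do not depend on time. It assumes neither continuity nor ellipticity of the coefficients.

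\begin{theorem}[{\cite[Theorem 2.6]{figalli}, \cite[Theorem 2.5]{trevisan}}]\label{t:sp}
Let $A:\R^d\to\R^{d\times d}$ and $\beta:\R^d\to\R^d$ be bounded and Borel, with $A$ symmetric and positive semidefinite. Put $L\varphi=A:D^2\varphi+\beta\cdot\nabla\varphi$. Let $m$ be a probability measure with $\int L\varphi\,dm=0$ for all $\varphi\in C_c^\infty(\R^d)$. Then there is a continuous process $(X_t)_{0\leq t\leq1}$ such that each $X_t$ has law $m$ and, for every $\varphi\in C_c^\infty(\R^d)$,
\[
\varphi(X_t)-\int_0^tL\varphi(X_s)\,ds
\]
is a martingale for the natural filtration of $X$.
\end{theorem}

For such a process it is standard (see \cite[Section 5.4]{ks}) that
\begin{equation}\label{e:mart}
M_t:=X_t-X_0-\int_0^t\beta(X_s)\,ds
\end{equation}
is a continuous martingale, with $\langle M\rangle_t=2\int_0^tA(X_s)\,ds$.

\section{Admissibility implies quadratic growth of convex functions}\label{s:growth}

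\begin{definition}
Let $\psi:\R^d\to\R$ be convex. A unit vector $v$ is a \emph{steep direction} for $\psi$ at $x$ if there is $p\in\partial\psi(x)$ with the following property: for every $\Lambda>0$ there is $\delta>0$ such that
\begin{equation}\label{e:steep}
\psi(x+y)-\psi(x)-p\cdot y\geq\Lambda\,(v\cdot y)^2\qquad\text{whenever }|y|<\delta.
\end{equation}
\end{definition}

The aim of this section is the following result.

\begin{proposition}\label{p:growth}
Let $T=a\rho$ be admissible in $U$, and let $\psi:\R^d\to\R$ be convex and Lipschitz. Then for $\rho$-almost every $x$, every steep direction $v$ for $\psi$ at $x$ satisfies $a(x)v=0$.
\end{proposition}

\subsection{Reduction to a bounded drift}
The measures $b$ and $c$ in \eqref{e:adm} may be singular with respect to $\rho$, so Theorem \ref{t:sp} does not apply directly. We absorb them by adding weighted half-lines to $T$.

\begin{lemma}\label{l:drift}
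Let $T$ be admissible in $U$ and let $0\leq\chi\in C_c^\infty(U)$. There are a finite measure $m$ on $\R^d$ with finite first moment, a Borel field $A$ of positive semidefinite matrices of trace one, and a Borel vector field $\beta$ with $|\beta|\leq1$, such that $Am-\chi T$ is positive semidefinite and
\begin{equation}\label{e:stat}
\int\big(A:D^2\varphi+\beta\cdot\nabla\varphi\big)\,dm=0\qquad\text{for all }\varphi\in C_c^\infty(\R^d).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\in C^\infty(\R^d)$. Applying \eqref{e:adm} to $\chi\varphi$ gives
\[
\int D^2\varphi:d(\chi T)=\int\nabla\varphi\cdot db_1+\int\varphi\,dc_1,
\]
where
\[
b_1=\chi b-2(a\nabla\chi)\rho,\qquad c_1=\nabla\chi\cdot b+\chi c-(a:D^2\chi)\rho
\]
are finite and compactly supported. The choice $\varphi=1$ shows that $c_1(\R^d)=0$. Therefore
\[
\int\varphi\,dc_1=\int\big(\varphi(x)-\varphi(0)\big)\,dc_1(x)=\int\!\!\int_0^1\nabla\varphi(sx)\cdot x\,ds\,dc_1(x).
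\]
So there is a finite, compactly supported vector measure $b_2$ such that
\begin{equation}\label{e:b2}
\int D^2\varphi:d(\chi T)=\int\nabla\varphi\cdot db_2.
\end{equation}
Write $b_2=\eta\,|b_2|$ with $|\eta|=1$, and define
\begin{align*}
T'&:=\int\!\!\int_0^\infty\eta(x)\otimes\eta(x)\,\delta_{x+s\eta(x)}\,e^{-s}\,ds\,d|b_2|(x),\\
b'&:=-\int\!\!\int_0^\infty\eta(x)\,\delta_{x+s\eta(x)}\,e^{-s}\,ds\,d|b_2|(x).
\end{align*}
Then $T'$ is positive semidefinite, $\tr T'$ has finite mass and finite first moment, and $|b'|\leq\tr T'$. For $\varphi\in C_c^\infty(\R^d)$ and $g(s)=\varphi(x+s\eta(x))$ we have
\[
\int_0^\infty\big(g''(s)-g'(s)\big)e^{-s}\,ds=-g'(0)=-\nabla\varphi(x)\cdot\eta(x).
\]
We integrate this against $|b_2|$ and add \eqref{e:b2}, to get
\[
\int D^2\varphi:d(\chi T+T')+\int\nabla\varphi\cdot db'=0.
\]
It remains to set $m=\tr(\chi T+T')$, and to define $A$ and $\beta$ by $Am=\chi T+T'$ and $\beta m=b'$.
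\end{proof}

\subsection{Spreading a point around its center of mass}

\begin{lemma}\label{l:spread}
Let $m$, $A$, $\beta$ be as in Lemma \ref{l:drift}, with $m\neq0$, and rescale $m$ to be a probability measure. There are numbers $t_j\downarrow0$ and Borel families $x\mapsto\nu_{x,j}$ of probability measures on $\R^d$ with the following properties. For $m$-almost every $x$,
\begin{equation}\label{e:moments}
\int y\,d\nu_{x,j}(y)=0,\qquad\frac1{2t_j}\int y\otimes y\,d\nu_{x,j}(y)\to A(x),\qquad\int|y|^4\,d\nu_{x,j}(y)\leq Ct_j^2,
\end{equation}
where $C=C(d)$. For every Lipschitz function $\psi$,
\begin{equation}\label{e:almost}
\left|\int\!\!\int\big(\psi(x+y)-\psi(x)\big)\,d\nu_{x,j}(y)\,dm(x)\right|\leq\Lip(\psi)\,t_j.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:stat}, Theorem \ref{t:sp} applies. Let $X$ be the resulting process, let $M$ be as in \eqref{e:mart}, and let $\nu_x^t$ be the conditional law of $M_t$ given $X_0=x$. Since $M$ is a martingale with $M_0=0$,
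\[
\E[M_t\mid X_0]=0,\qquad\E[M_t\otimes M_t\mid X_0]=2\int_0^t\E[A(X_s)\mid X_0]\,ds.
\]
We have $\tr\langle M\rangle_t=2t$. For any Borel set $K$, the Burkholder--Davis--Gundy inequality for the martingale $\mathbf 1_K(X_0)M$ then gives $\E[\mathbf 1_K(X_0)|M_t|^4]\leq Ct^2m(K)$. Hence $\E[|M_t|^4\mid X_0]\leq Ct^2$.

Let $A'$ be a bounded continuous matrix field. Both $X_s$ and $X_0$ have law $m$, so
\[
\E|A(X_s)-A(X_0)|\leq2\|A-A'\|_{L^1(m)}+\E|A'(X_s)-A'(X_0)|.
\]
The last term tends to zero as $s\to0$, because the paths are continuous. Such fields $A'$ are dense in $L^1(m)$, and thus $\E|A(X_s)-A(X_0)|\to0$. It follows that
\[
\frac1{2t}\int y\otimes y\,d\nu_x^t(y)\to A(x)\quad\text{in }L^1(m)\text{ as }t\to0.
\]
Choose $t_j\downarrow0$ along which the convergence holds almost everywhere, and put $\nu_{x,j}=\nu_x^{t_j}$. This gives \eqref{e:moments}.

A Lipschitz function $\psi$ is $m$-integrable, since $m$ has finite first moment, and so $\E\psi(X_t)=\E\psi(X_0)$. Moreover $|X_0+M_t-X_t|\leq t$, by \eqref{e:mart} and $|\beta|\leq1$. Therefore
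\[
\big|\E[\psi(X_0+M_t)-\psi(X_0)]\big|=\big|\E[\psi(X_0+M_t)-\psi(X_t)]\big|\leq\Lip(\psi)\,t,
\]
which is \eqref{e:almost}.
\end{proof}

\subsection{Proof of Proposition \ref{p:growth}}
Fix $0\leq\chi\in C_c^\infty(U)$ with $\chi\rho\neq0$. It is enough to prove the conclusion $\chi\rho$-almost everywhere. Let $m$, $A$, $\beta$ be given by Lemma \ref{l:drift}. Since $Am-\chi T$ is positive semidefinite, we have $\chi\rho=fm$ for a Borel function $f$, and $A-fa$ is positive semidefinite $m$-almost everywhere. At $\chi\rho$-almost every point we have $f>0$, and hence $\ker A\subset\ker a$. So it suffices to show that, for $m$-almost every $x$, all steep directions at $x$ lie in $\ker A(x)$.

Rescale $m$ and apply Lemma \ref{l:spread}. Set
\[
g_j(x):=\frac1{t_j}\int\big(\psi(x+y)-\psi(x)\big)\,d\nu_{x,j}(y).
\]
The measure $\nu_{x,j}$ has mean zero, so $g_j\geq0$ almost everywhere by Jensen's inequality. By \eqref{e:almost} and Fatou's lemma, $\liminf_jg_j(x)<\infty$ for $m$-almost every $x$.

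Fix such a point $x$ at which \eqref{e:moments} also holds. Pass to a subsequence along which $g_j(x)\leq\Gamma<\infty$. Let $v$ be a steep direction at $x$, let $p\in\partial\psi(x)$ be the corresponding vector, and put
\[
h(y):=\psi(x+y)-\psi(x)-p\cdot y.
\]
Then $h\geq0$ on $\R^d$. Using again that $\nu_{x,j}$ has mean zero,
\[
\int h\,d\nu_{x,j}=t_jg_j(x)\leq\Gamma t_j.
\]
Given $\Lambda>0$, take $\delta$ as in \eqref{e:steep}. We split into the regions $|y|<\delta$ and $|y|\geq\delta$ to obtain
\[
\int(v\cdot y)^2\,d\nu_{x,j}(y)\leq\frac1\Lambda\int h\,d\nu_{x,j}+\frac1{\delta^2}\int|y|^4\,d\nu_{x,j}(y)\leq\frac{\Gamma t_j}\Lambda+\frac{Ct_j^2}{\delta^2}.
\]
Divide by $t_j$ and let $j\to\infty$. By \eqref{e:moments}, $2\,v\cdot A(x)v\leq\Gamma/\Lambda$. Since $\Lambda$ is arbitrary and $A(x)$ is positive semidefinite, $A(x)v=0$. \qed

\section{Quadratic growth implies a decomposition into patches}\label{s:decomp}

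In this section we prove Theorem \ref{t:tensor}.

\subsection{The range of the Brenier map}

\begin{proposition}\label{p:range}
Let $T=a\rho$ be admissible in $U$. Let $\mu\ll\rho$ be a probability measure, and let $u:Q\to\R$ be a convex function with $(\nabla u)_\#(\leb^d|_Q)=\mu$. Then
\[
\im a(\nabla u(p))\subset\im D^2u(p)\qquad\text{for almost every }p\in Q.
\]
\end{proposition}

\begin{proof}
Define
\[
\psi(x):=\sup_{q\in Q}\big(q\cdot x-u(q)\big),\qquad x\in\R^d.
\]
The cube $Q$ is bounded and $u$ lies above an affine function. Hence $\psi$ is finite, convex and Lipschitz. The exceptional set of Proposition \ref{p:growth} for this $\psi$ is $\mu$-null, so its preimage under $\nabla u$ is Lebesgue null. Fix a point $p$ outside this preimage at which Theorem \ref{t:alex} holds, and let $x=\nabla u(p)$. The supremum defining $\psi(x)$ is attained at $p$, so
\[
\psi(x)=p\cdot x-u(p)\qquad\text{and}\qquad p\in\partial\psi(x).
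\]

Let $v$ be a unit vector in $\ker D^2u(p)$, and let $\Lambda>0$. For small $y$, put $q=2\Lambda(v\cdot y)v$. Then $p+q\in Q$, and $u(p+q)=u(p)+x\cdot q+o(|q|^2)$. Consequently, as $y\to0$,
\begin{align*}
\psi(x+y)&\geq(p+q)\cdot(x+y)-u(p+q)\\
&=\psi(x)+p\cdot y+q\cdot y-o(|q|^2)\\
&=\psi(x)+p\cdot y+\big(2\Lambda-o(1)\big)(v\cdot y)^2.
\end{align*}
Thus $v$ is a steep direction for $\psi$ at $x$, and Proposition \ref{p:growth} gives $a(x)v=0$. We have shown that $\ker D^2u(p)\subset\ker a(x)$. Both matrices are symmetric, so the claim follows on taking orthogonal complements.
\end{proof}

\subsection{Slicing along a plane field}

\begin{lemma}\label{l:slice}
Let $N>n$ and let $W\subset\R^N$ be an open cube. Let $F:W\to\R^d$ and $S:W\to G(d,n)$ be Borel maps. Suppose that, for almost every $w\in W$, the map $F$ has an approximate differential $DF(w)$ and
\[
S(w)\subset\im DF(w).
\]
Then the varifold $(F,S)_\#(\leb^N|_W)$ is a superposition of patches.
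\end{lemma}

\begin{proof}
After discarding a null set, we may define
\[
\Pi(w):=\big\{\xi\in(\ker DF(w))^\perp:\ DF(w)\xi\in S(w)\big\}.
\]
This is a Borel field of $n$-planes in $\R^N$, and $DF(w)$ maps $\Pi(w)$ isomorphically onto $S(w)$. Choose a Borel field $B(w)$ of $(N-n)\times N$ matrices with $\ker B(w)=\Pi(w)$.

Apply Theorems \ref{t:whitney} and \ref{t:alberti} along a sequence $\varepsilon\to0$. Up to a null set, $W$ is then a countable disjoint union of Borel sets $K$, each of which comes with $C^1$ maps $\widetilde F$ and $G$ such that
\begin{equation}\label{e:onK}
F=\widetilde F,\qquad DF=D\widetilde F,\qquad\ker DG=\Pi\qquad\text{on }K.
\end{equation}
It is enough to treat $(F,S)_\#(\leb^N|_K)$ for one such $K$.

Let $w_0\in K$. The map $G$ is a submersion near $w_0$. So there are open balls $Y\subset\R^n$ and $Z\subset\R^{N-n}$, centered at $y_0$ and $z_0$, and a $C^1$ diffeomorphism $\Phi$ of $Y\times Z$ onto a neighbourhood of $w_0=\Phi(y_0,z_0)$, such that $G(\Phi(y,z))=z$. Put $H=\widetilde F\circ\Phi$. If $\Phi(y,z)\in K$, then \eqref{e:onK} gives $\im D_y\Phi(y,z)=\Pi(\Phi(y,z))$, and hence
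\begin{equation}\label{e:tangent}
H(y,z)=F(\Phi(y,z)),\qquad\im D_yH(y,z)=S(\Phi(y,z)).
\end{equation}
In particular $D_yH(y_0,z_0)$ is injective. Shrink $Y$ and $Z$ so that $\|D_yH-D_yH(y_0,z_0)\|$ is everywhere at most half the least singular value of $D_yH(y_0,z_0)$. Then, for each $z\in Z$, the map $H(\cdot,z)$ is a bi-Lipschitz $C^1$ embedding of $Y$. Its image $M_z$ is a $C^1$ submanifold of finite $\hn$ measure. Countably many of the neighbourhoods $\Phi(Y\times Z)$ cover $K$. After subdividing $K$, we may therefore assume that $K\subset\Phi(Y\times Z)$.

Let $J=\det\big(D_yH^{\mathsf T}D_yH\big)^{1/2}$, which is positive. Set
\[
\theta(y,z):=\mathbf 1_K(\Phi(y,z))\,\frac{|\det D\Phi(y,z)|}{J(y,z)},\qquad E_{z,s}:=\{H(y,z):\ y\in Y,\ \theta(y,z)>s\}.
\]
For $z\in Z$ and $s>0$, the set $E_{z,s}$ is a Borel subset of $M_z$, and so it is a patch. Let $\varphi\geq0$ be Borel. By the area formula,
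\[
\var(E_{z,s})(\varphi)=\int_Y\varphi\big(H,\im D_yH\big)\,\mathbf 1_{\{\theta>s\}}\,J\,dy,
\]
which is a measurable function of $(z,s)$. By Fubini's theorem, \eqref{e:tangent} and the change of variables $w=\Phi(y,z)$,
\begin{align*}
\int_Z\int_0^\infty\var(E_{z,s})(\varphi)\,ds\,dz&=\int_Z\int_Y\varphi\big(H,\im D_yH\big)\,\theta J\,dy\,dz\\
&=\int_K\varphi\big(F(w),S(w)\big)\,dw.
\end{align*}
This is \eqref{e:super}, with $\lambda$ equal to Lebesgue measure on $Z\times(0,\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:tensor}}
Partition $U$ into countably many Borel sets with compact closure in $U$. By restricting $V$ to these sets and normalising, we may assume that $\mu=\|V\|$ is a compactly supported probability measure.

Let $u$ be given by Theorem \ref{t:brenier}, and let $\sigma$ be as in \eqref{e:random}. On the cube $W=Q\times(0,1)\subset\R^{d+1}$, define almost everywhere
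\[
F(p,r):=\nabla u(p),\qquad S(p,r):=\sigma(\nabla u(p),r).
\]
Then $(F,S)_\#(\leb^{d+1}|_W)=\mu\otimes V_x=V$. By Theorem \ref{t:alex}, $F$ is approximately differentiable almost everywhere, with $\im DF(p,r)=\im D^2u(p)$. The hypothesis on $V$ and Proposition \ref{p:range} give
\[
S(p,r)\subset\im a(\nabla u(p))\subset\im DF(p,r)\qquad\text{for almost every }(p,r)\in W.
\]
By Lemma \ref{l:slice}, $V$ is a superposition of patches.

To prove \eqref{e:pure}, choose a Borel field of $n$-planes $S(x)\subset\im a(x)$ on the set $\{\rank a\geq n\}$. Apply what we have just shown to $V=\rho|_{\{\rank a\geq n\}}\otimes\delta_{S(x)}$. If $\Sigma$ is purely $n$-unrectifiable, then
\[
\rho\big(\Sigma\cap\{\rank a\geq n\}\big)=\int\hn(\Sigma\cap E_\omega)\,d\lambda(\omega)=0.
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{t:main} and of the corollaries}\label{s:final}

For a field $a$ of positive semidefinite matrices, let $\pi(x)$ denote the orthogonal projection onto $\ker a(x)$. If $\alpha$ is positive semidefinite, then $\alpha:\pi(x)\geq0$, with equality exactly when $\im\alpha\subset\im a(x)$.

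\begin{proof}[Proof of Theorem \ref{t:main}]
For any $n$-varifold $V$, put
\[
T_V:=a\rho,\qquad\rho=n\|V\|,\qquad a(x)=\frac1n\int P_S\,dV_x(S).
\]
Then $\int P_S:\pi(x)\,dV(x,S)=\int a:\pi\,d\rho=0$. Hence $S\subset\im a(x)$ for $V$-almost every $(x,S)$. By Theorem \ref{t:tensor},
\begin{equation}\label{e:criterion}
\text{$V$ is a superposition of patches whenever $T_V$ is admissible.}
\end{equation}
Now $\int D^2\varphi:dT_V=\delta V(\nabla\varphi)$. If $\delta V$ is a Radon measure, then \eqref{e:adm} holds with $b=\delta V$ and $c=0$. The last assertion of the theorem follows from \eqref{e:super} with $\varphi(x,S)=\mathbf 1_\Sigma(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:currents}]
Write $N=\tau\|N\|$, where the $n$-vector $\tau(x)$ has mass norm one. The unit ball of the mass norm is the convex hull of the compact set of unit simple $n$-vectors. By measurable selection, there is thus a Borel family of probability measures $\widehat V_x$ on this set with $\tau(x)=\int\xi\,d\widehat V_x(\xi)$. Let $\widehat V=\|N\|\otimes\widehat V_x$, and let $V$ be the varifold obtained from $\widehat V$ by forgetting orientations.

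We claim that $V$ has bounded first variation. Let $Z\in C_c^\infty(\R^d;\R^d)$ and $f_t(x)=x+tZ(x)$. By the homotopy formula \cite[4.1.9]{federer}, there is a compactly supported normal current $C_t$ with
\[
\partial C_t=f_{t\#}\partial N-\partial N,\qquad\mass(C_t)\leq|t|\,\|Z\|_\infty\big(1+|t|\,\|DZ\|_\infty\big)^{n-1}\mass(\partial N).
\]
The current $f_{t\#}N-C_t$ has boundary $\partial N$. By minimality,
\[
\mass(N)\leq\int\big|\textstyle\bigwedge_nDf_t(x)\,\xi\big|\,d\widehat V(x,\xi)+\mass(C_t).
\]
The integral equals $\mass(N)+t\,\delta V(Z)+O(t^2)$. Letting $t\to0$ from both sides, we obtain $|\delta V(Z)|\leq\|Z\|_\infty\mass(\partial N)$, as claimed.

Theorem \ref{t:main} now gives $V=\int\var(E_\omega)\,d\lambda(\omega)$, with $E_\omega$ contained in a $C^1$ submanifold $M_\omega$. It remains to orient the patches. Choose a Borel orientation $S\mapsto\xi(S)$ of the $n$-planes. Let $\vartheta(x,S)\in[0,1]$ be the conditional probability, under $\widehat V$, of the orientation $\xi(S)$ given $(x,S)$. For $0<s<1$, let $R_{\omega,s}$ be the current of integration over $E_\omega$, oriented at $x$ by $\xi(T_xM_\omega)$ if $\vartheta(x,T_xM_\omega)>s$, and by $-\xi(T_xM_\omega)$ otherwise. For every test form $\phi$,
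\[
\int\!\!\int_0^1R_{\omega,s}(\phi)\,ds\,d\lambda(\omega)=\int(2\vartheta-1)\,\langle\xi(S),\phi(x)\rangle\,dV=\int\langle\xi,\phi(x)\rangle\,d\widehat V=N(\phi).
\]
Finally, $\int\!\int_0^1\mass(R_{\omega,s})\,ds\,d\lambda=\int\hn(E_\omega)\,d\lambda=\|V\|(\R^d)=\mass(N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:complex}]
For a complex $k$-plane $S$, let $\xi(S)$ be its complex orientation. By strong positivity and measurable selection, there is a $2k$-varifold $V$, concentrated on complex planes, such that $\Theta(\phi)=\int\langle\xi(S),\phi(x)\rangle\,dV(x,S)$ for all test forms $\phi$. Let $\omega_0$ be the standard K\"ahler form. On a complex $k$-plane $S$ one has
\[
\big\langle\xi(S),\,dd^c\varphi\wedge\omega_0^{k-1}\big\rangle=c_k\,P_S:D^2\varphi,
\]
with a constant $c_k>0$. Hence, for every test function $\varphi$,
\[
c_k\int D^2\varphi:dT_V=\Theta\big(dd^c(\varphi\,\omega_0^{k-1})\big)=0.
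\]
By \eqref{e:criterion}, $V=\int\var(E_\omega)\,d\lambda(\omega)$. Since $V$ is concentrated on complex planes, so is $\var(E_\omega)$ for $\lambda$-almost every $\omega$. The result follows by applying \eqref{e:super} to the positive and negative parts of $\langle\xi(S),\phi(x)\rangle$, for real test forms $\phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:semimart}]
Write $X=X_0+M+D$, where $M$ is a continuous local martingale and $D$ is continuous and of locally finite variation. Fix an integer $j\geq1$. Let $\zeta$ be the minimum of $j$ and the first time at which the sum of $\kappa$ and the total variation of $D$ reaches $j$. Define a finite positive semidefinite matrix-valued measure $T=a\rho$ by
\[
\int g\,dT:=\E\int_0^\zeta g(X_t)\,\alpha_t\,d\kappa_t.
\]
For $\varphi\in C_c^\infty(\R^d)$, It\^o's formula gives
\[
\int D^2\varphi:dT=2\,\E\varphi(X_\zeta)-2\,\E\varphi(X_0)-2\,\E\int_0^\zeta\nabla\varphi(X_t)\cdot dD_t.
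\]
So $T$ is admissible. Moreover,
\[
\E\int_0^\zeta\alpha_t:\pi(X_t)\,d\kappa_t=\int a:\pi\,d\rho=0.
\]
Hence, almost surely, $\rank\alpha_t\leq\rank a(X_t)$ for $d\kappa$-almost every $t\leq\zeta$. By \eqref{e:pure},
\[
\E\int_0^\zeta\mathbf 1_{\{X_t\in\Sigma,\ \rank\alpha_t\geq n\}}\,d\kappa_t\leq\rho\big(\Sigma\cap\{\rank a\geq n\}\big)=0.
\]
As $j\to\infty$ we have $\zeta\to\infty$ almost surely, and the corollary follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{lusin} G. Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. 100 (1991), 110--118.

\bibitem{rankone} G. Alberti, \emph{Rank one property for derivatives of functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A 123 (1993), 239--274.

\bibitem{am} G. Alberti and A. Massaccesi, \emph{On some geometric properties of currents and Frobenius theorem}, Rend. Lincei Mat. Appl. 28 (2017), 861--869.

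\bibitem{allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem{as} L. Ambrosio and H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 25 (1997), 27--49.

\bibitem{adhr} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{be} S. Brendle and M. Eichmair, \emph{Proof of the Michael--Simon--Sobolev inequality using optimal transport}, J. Reine Angew. Math. 804 (2023), 1--10.

\bibitem{brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{arcata} J. E. Brothers (ed.), \emph{Some open problems in geometric measure theory and its applications suggested by participants of the 1984 AMS summer institute}, Proc. Sympos. Pure Math. 44 (1986), 441--464.

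\bibitem{ddg} G. De Philippis, A. De Rosa and F. Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018), 1123--1148.

\bibitem{dgpr} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, \emph{Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality}, arXiv:2609.34573.

\bibitem{dr} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. (2) 184 (2016), 1017--1039.

\bibitem{dujardin} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. 20 (2010), 398--415.

\bibitem{federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{figalli} A. Figalli, \emph{Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients}, J. Funct. Anal. 254 (2008), 109--153.

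\bibitem{kallenberg} O. Kallenberg, \emph{Foundations of modern probability}, 2nd ed., Springer, 2002.

\bibitem{ks} I. Karatzas and S. E. Shreve, \emph{Brownian motion and stochastic calculus}, 2nd ed., Springer, 1991.

\bibitem{krylov} N. V. Krylov, \emph{Controlled diffusion processes}, Springer, 1980.

\bibitem{menne} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013), 709--763.

\bibitem{santilli} M. Santilli, \emph{The optimal isoperimetric inequality for varifolds}, arXiv:2609.24716.

\bibitem{schioppa} A. Schioppa, \emph{Unrectifiable normal currents in Euclidean spaces}, arXiv:1608.01635.

\bibitem{serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{smirnov} S. K. Smirnov, \emph{Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. 5 (1994), 841--867.

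\bibitem{trevisan} D. Trevisan, \emph{Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients}, Electron. J. Probab. 21 (2016), paper no. 22.

\bibitem{villani} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\bibitem{zworski} M. Zworski, \emph{Decomposition of normal currents}, Proc. Amer. Math. Soc. 102 (1988), 831--839.

\end{thebibliography}

\end{document}
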